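\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vf}{{\varphi}}

\begin{document}
\title[Rough isometry of random sets]{Rough isometry of random subsets of $\bbZ^d$ via Erd\H os--R\'enyi type estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 60K35. Secondary: 60F15, 60G60, 51F30}
\keywords{rough isometry, percolation, Poisson processes, Erd\H os--R\'enyi law, multiscale analysis}

\begin{abstract}
We prove that in every dimension two Bernoulli site percolations on $\bbZ^d$, or two Poisson processes in $\bbR^d$, are almost surely roughly isometric. This answers a question of Szegedy and Benjamini, whose case $d=1$ was settled by Basu and Sly. The result holds for all random colourings with uniform finite energy, with no independence, mixing or stationarity. The rough isometry comes from a bi-Lipschitz homeomorphism of $\bbR^d$ whose distortion has the optimal order.
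\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Let $A$ be the random set which contains each point of $\bbZ^d$ independently with probability $p\in(0,1)$. Denote by $\ell_n$ the side of the largest cube in $[-n,n]^d$ which misses $A$. The simplest case of the Erd\H os--R\'enyi law \cite{ER}, stated in dimension $d$, is that almost surely (a.s.)
\begin{equation}\label{ER}
\lim_{n\to\infty}\frac{\ell_n^d}{\ln n}=\frac d{|\ln(1-p)|}.
\end{equation}
Thus $A$ has arbitrarily large holes, whose shapes and positions change from one sample to another. The question is whether two samples nevertheless have the same large scale geometry. Sets $A,A'\subset\bbR^d$ are called roughly isometric (or quasi-isometric) if there are a map $T:A\to A'$ and a constant $C$ such that
\begin{equation}\label{rough}
C^{-1}|x-y|-C\le|Tx-Ty|\le C|x-y|+C,\qquad x,y\in A,
\end{equation}
and every point of $A'$ is within distance $C$ of $T(A)$.

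As recounted in \cite{Pe}, the problem goes back to a question of Ab\'ert on infinite percolation clusters in Cayley graphs. Szegedy proposed the above version for two independent samples in $\bbZ^2$ and in $\bbZ$, and Benjamini raised it independently for $\bbZ^d$. For $d=1$ Peled \cite{Pe} matched the first $n$ points with constants of order $\sqrt{\ln n}$, and Basu and Sly \cite{BS} then proved that the answer is positive. They also solved the Lipschitz embedding problem of \cite{GLR}, and this embedding theorem was carried over to higher dimensions in \cite{BSS}. An embedding may miss large parts of the target, so it does not give a rough isometry. As far as we know, the question has remained open for every $d\ge2$.

Here we answer it in all dimensions. The argument has a parallel in the functional form of the Erd\H os--R\'enyi law, introduced in \cite{Bo} and extended by Kifer \cite{Ki} to slow motions in averaging. In \cite{Ki} the slow variable is frozen on windows of logarithmic length and two bounds are proved: fluctuations of large action appear in no window, and every fluctuation of small action appears in some window. In our problem the analogue of the slow variable is the local dilation of the map under construction. Around a hole of either set we freeze it at a value which shrinks the hole by a large factor $M$. By a similar upper bound, a hole seen at scale $n$ has action $O(\ln n)$. The shrunken hole has action $O(M^{-d}\ln n)$, so by a similar lower bound the other set contains a copy of it within a distance much smaller than $n$. A slight bending of the map then reaches this copy. Both bounds fail in some places, and these places are treated in turn as holes of the next scale.

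The result goes beyond \cite{BS} in three ways. It covers every dimension. It matches all colours of a random colouring at once, by a homeomorphism of $\bbR^d$ whose distortion is optimal up to an absolute factor. It also needs only a finite energy condition, so that it applies, for instance, to Gibbs fields at all temperatures. We do not treat the intrinsic graph metric of percolation clusters, which appears in Ab\'ert's original question.

Section \ref{sec2} gives the setup and the statements. Section \ref{sec3} contains the probabilistic part of the proof and Section \ref{sec4} the deterministic part. In the Appendix we list some applications and deduce the optimality of the distortion from (\ref{ER}).

\section{Preliminaries and main results}\label{sec2}

We use the maximum norm $|\cdot|$ on $\bbR^d$, so the closed balls $B(z,r)$ are cubes. The Hausdorff distance is denoted by $H$. Let $\cA$ be a set of $q\ge2$ colours. A colouring is a map $\xi:\bbZ^d\to\cA$, and for $U\subset\bbR^d$ we write $\xi(U)$ for the set of colours which occur in $U\cap\bbZ^d$. We consider random colourings $\eta$ satisfying the uniform finite energy condition
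\begin{equation}\label{FE}
P\big(\eta(x)=a\,\big|\,\eta(y),\,y\ne x\big)\ge\delta\quad\mbox{a.s. for all }x\in\bbZ^d,\ a\in\cA,
\end{equation}
where $0<\delta\le1/q$.

\begin{theorem}\label{main}
There are a Borel set $\cR\subset\cA^{\bbZ^d}$ and constants $K,\Delta$, depending only on $d$ and $\delta$, with the following properties.

(i) Every random colouring satisfying (\ref{FE}) belongs to $\cR$ a.s.

(ii) For any $\xi,\eta\in\cR$ there is a homeomorphism $f$ of $\bbR^d$ such that
\begin{equation}\label{bilip}
K^{-1}|x-y|\le|f(x)-f(y)|\le K|x-y|\quad\mbox{for all }x,y\in\bbR^d,
\end{equation}
\begin{equation}\label{haus}
H\big(f(\xi^{-1}(a)),\,\eta^{-1}(a)\big)\le\Delta\quad\mbox{for all }a\in\cA.
\end{equation}

(iii) $K\le C_0(\delta^{-1}\ln\delta^{-1})^{1/d}$, where $C_0$ is an absolute constant.
\end{theorem}

Only the value of $C_0$ can be improved in (iii), see Section \ref{sharp}. Since (ii) is deterministic, the joint law of the two random objects plays no role in the following corollaries.

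\begin{corollary}\label{cor1}
Let $d\ge1$. Suppose that each of $A,A'$ is either a Bernoulli site percolation on $\bbZ^d$ with a parameter in $(0,1)$ or a homogeneous Poisson process in $\bbR^d$. Then $A$ and $A'$ are a.s. roughly isometric, with a constant which depends only on $d$ and the two parameters.
\end{corollary}

\begin{corollary}\label{cor2}
If $\xi$ and $\eta$ satisfy (\ref{FE}), then a.s. there is a bi-Lipschitz injection $\iota:\bbZ^d\to\bbZ^d$ with $\eta\circ\iota=\xi$, whose constant depends only on $d$ and $\delta$.
\end{corollary}

Corollary \ref{cor2} extends the embedding theorem of \cite{BSS} beyond i.i.d. fields.

Several ingredients of the proof come from earlier work. The multiscale scheme, in which a bad block is measured by its chance of being accepted by the other field and a good block contains partners for all mildly bad sub-blocks, is that of \cite{BS} and \cite{BSS} (see also \cite{Ga}). Our recursion (\ref{rec}) is of the type studied in \cite{DR}. The description of a homeomorphism by a contraction is Minty's parametrization \cite{Mi}, and the logarithmic cutoff of Lemma \ref{glue} is classical. Two features make the scheme work for rough isometries in any dimension. The weight of a cube depends only on the colours inside it, so no random boundaries are needed. Moreover, contractions form a convex set, so the dilation can be reset at every scale without accumulating distortion.

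\section{Erd\H os--R\'enyi type estimates}\label{sec3}

\subsection{Basic definitions}
Set
\begin{equation}\label{par1}
\gamma=2^{-d-7},\qquad m=\frac{10d+1}\gamma,\qquad M=\big\lceil(8m\delta^{-1}\ln\delta^{-1})^{1/d}\big\rceil\ge2 .
\end{equation}
Let $L_0$ be a multiple of $M$, and for $j\ge0$ put
\begin{equation}\label{par2}
L_{j+1}=L_j^8,\qquad w_j=\gamma\ln L_j,\qquad g_j=16w_j=2w_{j+1},\qquad\ve_j=L_j^{-1/6}.
\end{equation}
Note that $\exp(-2^dg_j)=L_j^{-1/8}$. Below, $c$ and $C$ denote positive constants which depend on $d$ and $\delta$ but not on $j$ or $L_0$. We take $L_0=L_0(d,\delta)$ so large that all inequalities which require $L_j$ to be large are valid.

A \emph{$j$-cell} is a cube $L_j(z+[0,1)^d)$ and a \emph{$j$-box} is a cube $ML_j(z+[0,1)^d)$, where $z\in\bbZ^d$. A $j$-box is a union of $j$-cells, and a $(j+1)$-cell is a union of $j$-boxes. For $\tau\in L_j\bbZ^d$ the homothety
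\[
h_\tau(x)=x/M+\tau
\]
maps $j$-boxes onto $j$-cells.

For any colouring $\xi$ we will give each $j$-cell $Q$ a weight $W_j(Q)\in\{0\}\cup[w_j,\infty)$. The weight of a union of $j$-cells is the sum of their weights. A $j$-cell or a $j$-box is \emph{good} if its weight is zero and \emph{bad} otherwise.

For a union $D$ of $j$-boxes, let $\#D$ be their number, and let $D^+$ be the union of all $j$-boxes at distance zero from $D$. A finite nonempty union $D$ of bad $j$-boxes is a \emph{$j$-defect} of $\xi$ if all $j$-boxes in $D^+\setminus D$ are good. It is \emph{light} if $W_j(D)\le2^dg_j$, and then $\#D\le2^{d+4}$.

We define by induction on $j$ both the weights and the relation ``$\eta$ \emph{accepts} $(\xi,D)$ at $\tau$'', where $\eta$ is a second colouring, $D$ is a $j$-defect of $\xi$ and $\tau\in L_j\bbZ^d$.

\smallskip
\emph{Level $0$.} Put $W_0(Q)=0$ if $\xi(Q)=\cA$, and $W_0(Q)=2(L_0/M)^d\ln\delta^{-1}$ otherwise. We say that $\eta$ accepts $(\xi,D)$ at $\tau$ if $\eta(h_\tau S)=\xi(S)$ for every $0$-box $S\subset D^+$.

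\smallskip
\emph{Weights at level $j+1$.} A $(j+1)$-cell $Q$ is \emph{rich} for a colouring $\eta$ if the following holds. Whenever $E$ is a light $j$-defect of some colouring $\xi$, $\sigma\in L_j\bbZ^d$, and the $L_j^4$-neighbourhood of $h_\sigma E^+$ lies in $Q$, the colouring $\eta$ accepts $(\xi,E)$ at some $\tau$ with $|\tau-\sigma|\le L_j^4$. For any colouring put
\begin{equation}\label{rec}
\begin{gathered}
V(Q)=\big((1+\ve_j)W_j(Q)-g_j\big)_+,\\
W_{j+1}(Q)=\begin{cases}0&\mbox{if $Q$ is rich and }V(Q)=0,\\ w_{j+1}+V(Q)&\mbox{otherwise.}\end{cases}
\end{gathered}
\end{equation}

\smallskip
\emph{Acceptance at level $j+1$.} Let $D$ be a $(j+1)$-defect of $\xi$. Join two bad $j$-boxes of $\xi$ in $D^+$ if their distance is at most $L_j^3$. The union of the boxes in a connected component of this graph is called a \emph{group}. A group is \emph{inner} if its distance from the complement of $D^+$ exceeds $L_j^3$. An inner group is a $j$-defect. A group is \emph{deep} if it meets $D$, and \emph{shallow} otherwise.

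We say that $\eta$ accepts $(\xi,D)$ at $\tau$ if to each inner group $E$ one can assign $\tau_E\in L_j\bbZ^d$, with $|\tau_E-\tau|\le L_j^2$, so that
\begin{itemize}
\item[(A1)] $\eta$ accepts $(\xi,E)$ at $\tau_E$ for every inner group $E$;
\item[(A2)] every bad $j$-cell of $\eta$ in $h_\tau D^+$ lies in $h_{\tau_E}E^+$ for some deep inner group $E$.
\end{itemize}

Since $L_j^3/M>2L_j+2L_j^2$, the sets $h_{\tau_E}E^+$ are disjoint and lie in $h_\tau D^+$, whatever the choice of the $\tau_E$. It follows by induction that $W_j(Q)$ depends only on the colours in $Q$, and that acceptance depends only on $\xi$ in $D^+$ and on $\eta$ in $h_\tau D^+$. Both notions are invariant under translations preserving the relevant grids.

\begin{lemma}\label{sparse}
(i) Consider the bad $j$-boxes which lie in good $(j+1)$-cells and meet a given set of diameter less than $L_{j+1}$. Their total weight is at most $2^dg_j$ and their number is at most $2^{d+4}$.

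(ii) Let $D$ be a $(j+1)$-defect. A shallow group has at most $2^{d+4}$ boxes, diameter at most $CL_j^3$ and weight at most $2^dg_j$. A deep group lies within distance $CL_j^3$ of $D$, and hence is inner.
\end{lemma}

\begin{proof}
The set in (i) meets at most $2^d$ cells of level $j+1$. A good one satisfies $W_j(Q)\le g_j=16w_j$, which gives (i).

All $(j+1)$-cells in $D^+\setminus D$ are good. A connected family of $2^{d+4}+1$ bad $j$-boxes in $D^+\setminus D$ would have diameter at most $CL_j^3$, contradicting (i). So every connected family there has at most $2^{d+4}$ boxes, and (ii) follows.
\end{proof}

Now let $\eta$ satisfy (\ref{FE}). For a bounded set $U$, denote by $P_U$ and $E_U$ the probability and expectation given $\eta$ outside $U$. Inequalities involving them are meant a.s.

We will use the following rule, which is obtained by successive conditioning. Let $U_1,\dots,U_k\subset U$ be disjoint, and let $Y_i\ge0$ depend only on $\eta$ in $U_i$. If $E_{U_i}Y_i\le c_i$ for constants $c_i$, then $E_U\prod Y_i\le\prod c_i$. The same holds with both inequalities reversed.

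Put $m_0=2m$ and $m_{j+1}=m_j/(1+\ve_j)$, so that $m\le m_j\le2m$.

\begin{proposition}\label{prob}
For every $j\ge0$ and every $j$-cell $Q$, the weight of $Q$ in $\eta$ satisfies
\begin{equation}\label{up}
E_Q\big[e^{m_jW_j(Q)};\,W_j(Q)>0\big]\le L_j^{-10d}.
\end{equation}
For every colouring $\xi$, every $j$-defect $D$ of $\xi$ and every $\tau\in L_j\bbZ^d$,
\begin{equation}\label{low}
P_{h_\tau D^+}\big\{\eta\mbox{ accepts }(\xi,D)\mbox{ at }\tau\big\}\ge e^{-W_j(D)}.
\end{equation}
\end{proposition}

The proof is by induction on $j$. For $j=0$, the choice of $M$ bounds the left side of (\ref{up}) by
\[
q(1-\delta)^{L_0^d}\exp\big(4m(L_0/M)^d\ln\delta^{-1}\big)\le qe^{-\delta L_0^d/2}\le L_0^{-10d}.
\]
To get (\ref{low}), consider a $0$-box $S\subset D^+$. If $\xi(S)\ne\cA$, then all $M^d$ cells of $S$ are bad. Prescribing $\eta$ on $h_\tau S$, we obtain $\eta(h_\tau S)=\xi(S)$ with conditional probability at least $\delta^{L_0^d}=e^{-W_0(S)/2}$. If $\xi(S)=\cA$, we need only that $h_\tau S$ be good, and this has conditional probability at least $1/2$. There are at most $3^d\#D$ boxes of the second kind, and $3^d\#D\ln2\le W_0(D)/2$. This proves (\ref{low}) for $j=0$.

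In the next two subsections we assume both bounds at level $j$ and prove them at level $j+1$.

\subsection{The upper bound}
Let $Q$ be a $(j+1)$-cell. We first estimate the probability that it is not rich. Translating $\xi$ and $E$ by $M\sigma$, we may assume that $\sigma=0$ in the definition of richness. Then $E$ consists of at most $2^{d+4}$ boxes in $MQ$. So there are at most $\exp(CL_j^d)$ choices for $E$ together with the restriction of $\xi$ to $E^+$.

Fix one such choice. A set of $n$ cells meets at most $n^2$ of its translates by $L_j\bbZ^d$. Hence there are at least $cL_j^{3d}$ vectors $\tau$ with $|\tau|\le L_j^4$ for which the sets $h_\tau E^+\subset Q$ are disjoint. By (\ref{low}), each of them gives acceptance with conditional probability at least $L_j^{-1/8}$. Therefore
\begin{equation}\label{poor}
P_Q\{Q\mbox{ is not rich}\}\le\exp\big(CL_j^d-cL_j^{3d-1/8}\big)\le e^{-L_j}.
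\end{equation}

Next, $Q$ consists of $L_j^{7d}$ cells of level $j$, so (\ref{up}) gives
\[
E_Qe^{m_jW_j(Q)}\le(1+L_j^{-10d})^{L_j^{7d}}\le2.
\]
If $V(Q)>0$, then $m_{j+1}W_{j+1}(Q)=m_jW_j(Q)-m_{j+1}w_{j+1}$. If $Q$ is bad and $V(Q)=0$, then $Q$ is not rich and has weight $w_{j+1}$. Since $e^{mw_{j+1}}=L_{j+1}^{10d+1}$, we obtain
\[
E_Q\big[e^{m_{j+1}W_{j+1}(Q)};\,W_{j+1}(Q)>0\big]\le2L_{j+1}^{-10d-1}+L_{j+1}^{20d+2}e^{-L_j}\le L_{j+1}^{-10d}.
\]

\subsection{The lower bound}
Fix $\xi$, a $(j+1)$-defect $D$ of $\xi$, and $\tau$. Put $\beta=L_j^{-10d}$. By (\ref{up}), a $j$-cell is bad for $\eta$ with conditional probability at most $\beta$.

For each inner group $E$ we will define an event $G_E$, depending on $\eta$ in a set $U_E$, such that
\begin{equation}\label{group}
-\ln P_{U_E}(G_E)\le\sum_{Q:\,Q\cap E\ne\emptyset}\Big(1+\big((1+\ve_j)W_j(E\cap Q)-g_j\big)_+\Big).
\end{equation}
Here $Q$ runs over $(j+1)$-cells, and all weights are those of $\xi$. Let $n(E)$ be the number of terms in the sum, and put $p=e^{-W_j(E)}$.

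\smallskip
\emph{Groups with $\#E>L_j^{1/5}$.} Such a group is deep by Lemma \ref{sparse}. Put $U_E=h_\tau E^+$, and let $G_E$ be the event that $\eta$ accepts $(\xi,E)$ at $\tau_E=\tau$.

A walk around a spanning tree of $E$ visits all its boxes and has at most $2\#E$ terms. Any $L_j$ consecutive terms form a set of diameter at most $2L_j^4$, which meets at most $2^d$ cells of level $j+1$. Hence
\[
n(E)\le2^d(2\#E/L_j+1)\le\ve_j\#E/16 .
\]
Since $W_j(E)\ge w_j\#E$, this gives $W_j(E)\le(1+\ve_j)W_j(E)-n(E)g_j$. Now (\ref{group}) follows from (\ref{low}).

\smallskip
\emph{Groups with $\#E\le L_j^{1/5}$.} There are at least $L_j$ admissible values of $\tau_E$, and $E^+$ has at most $3^dL_j^{1/5}$ boxes. So we can choose $N=\lceil L_j^{1/2}\rceil$ admissible values $\tau_1,\dots,\tau_N$ for which the sets $U_k=h_{\tau_k}E^+$ are disjoint. Their union $U_E$ has at most $L_j$ cells.

Call the $k$-th trial a success if $\eta$ accepts $(\xi,E)$ at $\tau_k$ and, when $E$ is shallow, all $j$-cells in $U_k$ are good. A success has $P_{U_k}$-probability at least $p/2$. For a deep group this follows from (\ref{low}). For a shallow one we use also that $p\ge L_j^{-1/8}\ge2L_j\beta$. Let $G_E$ be the event that, for some $k$, the $k$-th trial is a success and all $j$-cells in $U_E\setminus U_k$ are good.

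Examine the trials in order, and stop at the first one which is a success or contains a bad cell. Under $P_{U_E}$, let $s$ be the probability of stopping at a success and $r$ the probability of not stopping. Then $s\ge Npr/2$ and $r\ge1-s-L_j\beta$. After stopping, the unexamined cells are all good with conditional probability at least $1-L_j\beta$. Hence
\[
P_{U_E}(G_E)\ge(1-L_j\beta)s\ge\frac{(1-L_j\beta)^2}{1+2/(Np)} .
\]
As $2/N\le\exp(-2^dg_j)$, we get
\[
-\ln P_{U_E}(G_E)\le1+(W_j(E)-2^dg_j)_+ .
\]
The diameter of $E$ is less than $L_{j+1}$, so $n(E)\le2^d$, and (\ref{group}) follows.

\smallskip
The sets $U_E$ are disjoint subsets of $h_\tau D^+$. If all the events $G_E$ occur and all remaining $j$-cells of $h_\tau D^+$ are good, then (A1) and (A2) hold. There are at most $3^dL_j^{7d}\#D$ remaining cells, so they are all good with conditional probability at least $e^{-\#D}$.

It remains to add the bounds (\ref{group}). Fix a $(j+1)$-cell $Q\subset D^+$, and let $E_1,\dots,E_k$ be the inner groups meeting it. Put $a_i=(1+\ve_j)W_j(E_i\cap Q)\ge w_j$. We claim that
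\begin{equation}\label{cell}
\sum_{i=1}^k\big(1+(a_i-g_j)_+\big)\le V(Q)+32 .
\end{equation}
For $k\le32$ this follows from $\sum(a_i-g_j)_+\le(\sum a_i-g_j)_+\le V(Q)$. For $k>32$, note that each term equals $a_i+1-\min(a_i,g_j)\le a_i-w_j/2$. The sum is then at most $\sum a_i-g_j\le V(Q)$.

The set $D^+$ has at most $(3M)^d\#D$ cells of level $j+1$, and $V$ vanishes on those outside $D$. Each $(j+1)$-box of $D$ contains a bad cell. Thus minus the logarithm of the conditional probability of acceptance is at most
\[
\sum_{Q\subset D}V(Q)+C\#D\le\sum_{Q\subset D}V(Q)+w_{j+1}\#D\le W_{j+1}(D).
\]
This completes the proof of Proposition \ref{prob}. \qed

\section{Construction of the homeomorphism}\label{sec4}

\subsection{Basic estimates}
Fix two colourings $\xi_1,\xi_2$. Write $i'=3-i$ for $i=1,2$, and put
\[
\rho=\frac{M-1}{M+1},\qquad\rho^*=\frac M{M+1}.
\]
To a $\rho^*$-Lipschitz map $\vf:\bbR^d\to\bbR^d$ we associate
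\[
F_1(u)=u-\vf(u),\qquad F_2(u)=u+\vf(u).
\]
By the contraction principle these are bijections of $\bbR^d$, and
\begin{equation}\label{F}
(M+1)^{-1}|u-v|\le|F_i(u)-F_i(v)|\le2|u-v| .
\end{equation}
The required homeomorphism will be $f=F_2\circ F_1^{-1}$. Exchanging the two colourings corresponds to replacing $\vf$ by $-\vf$.

\begin{lemma}\label{glue}
Let $\vf,\psi$ be $\lambda$-Lipschitz with $\lambda\le1$. Let $\Lambda>1$, $s>0$ and $|\vf(v)-\psi(v)|\le s$. Then there is a $(\lambda+3/\ln\Lambda)$-Lipschitz map which equals $\psi$ on $B(v,s)$ and $\vf$ outside $B(v,\Lambda s)$.
\end{lemma}

\begin{proof}
Let $\chi$ equal $1$ on $B(v,s)$, vanish outside $B(v,\Lambda s)$, and equal $1-\ln(|u-v|/s)/\ln\Lambda$ in between. For $|u-v|\ge s$ we have $|\vf(u)-\psi(u)|\le3|u-v|$, while the local Lipschitz constant of $\chi$ at $u$ is at most $(|u-v|\ln\Lambda)^{-1}$. So the local Lipschitz constant of $\chi\psi+(1-\chi)\vf$ is everywhere at most $\lambda+3/\ln\Lambda$. The global bound follows by passing along segments.
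\end{proof}

Put
\[
k_\tau(x)=\tfrac12(x+h_\tau x),\qquad\psi_{i,\tau}(u)=(-1)^i(\rho u-\rho^*\tau).
\]
The map $k_\tau$ is a homothety with ratio in $(1/2,1)$. A direct computation shows that, for $u=k_\tau(x)$,
\begin{equation}\label{psi}
\psi_{i,\tau}(u)=\tfrac12(-1)^i(x-h_\tau x).
\end{equation}
Thus $\vf(u)=\psi_{i,\tau}(u)$ means that $F_i(u)=x$ and $F_{i'}(u)=h_\tau x$.

A \emph{$j$-patch} of $\vf$ is a triple $(i,D,\tau)$ such that $D$ is a $j$-defect of $\xi_i$, the colouring $\xi_{i'}$ accepts $(\xi_i,D)$ at $\tau$, and $\vf=\psi_{i,\tau}$ on $k_\tau D^+$. The set $k_\tau D^+$ is the \emph{support} of the patch. Its images under $F_i$ and $F_{i'}$ are $D^+$ and $h_\tau D^+$. We say that the patch \emph{covers} the cells of $\xi_i$ in $D^+$ and the cells of $\xi_{i'}$ in $h_\tau D^+$.

We call $\vf$ \emph{$j$-adapted} if it has a family of $j$-patches which cover all bad $j$-cells of both colourings and whose supports are at distance at least $L_j$ from one another.

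\subsection{Passing to the next smaller scale}
Put $\kappa_j=7/\sqrt{\ln L_j}$. For large $L_0$ we have $\sum_j\kappa_j\le\rho^*-\rho$.

\begin{proposition}\label{descent}
Let $\vf$ be $(j+1)$-adapted and $\lambda$-Lipschitz, where $\rho\le\lambda\le\rho^*-\kappa_j$. Then there is a $j$-adapted $(\lambda+\kappa_j)$-Lipschitz map $\vf'$ with $|\vf'-\vf|\le L_j^7$. Moreover, $\vf'(u)=\vf(u)$ unless, for some $i$, the point $F_i(u)$ is within distance $L_j^7$ of a bad $j$-cell of $\xi_i$.
\end{proposition}

\begin{proof}
Call the given $(j+1)$-patches \emph{old}, and call a point \emph{free} if it lies in no old support. If $u$ is free, then $F_i(u)$ lies in a good $(j+1)$-cell of $\xi_i$ for both values of $i$.

\smallskip
\emph{Step 1: translations inside the old patches.} Let $(i,D,\tau)$ be an old patch, and let the vectors $\tau_E$ satisfy (A1) and (A2). For each inner group $E$ take a $20L_j^{-3}$-Lipschitz function $\chi_E$ with values in $[0,1]$, equal to $1$ within distance $L_j^3/20$ of $k_\tau E$ and to $0$ beyond distance $L_j^3/10$. The sets $k_\tau E$ are more than $L_j^3/2$ away from one another and from the complement of $k_\tau D^+$.

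Add $\chi_E(\psi_{i,\tau_E}-\psi_{i,\tau})$ to $\vf$, for all old patches and all their inner groups, and call the result $\vf_1$. Each difference $\psi_{i,\tau_E}-\psi_{i,\tau}$ is a constant of norm at most $L_j^2$. So $\vf_1$ is $(\lambda+20/L_j)$-Lipschitz.

The set $k_{\tau_E}E^+$ lies within distance $L_j^2$ of $k_\tau E$. Hence each $(i,E,\tau_E)$ is a $j$-patch of $\vf_1$, and the supports of these patches are at least $L_j$ apart. We call such a patch deep or shallow according to $E$. By Lemma \ref{sparse}(ii),
\begin{equation}\label{deep}
\mbox{supports of deep patches are at least $L_{j+1}/2$ away from free points.}
\end{equation}

From now on $F_1,F_2$ are the maps associated with $\vf_1$. They have not changed at free points. They also map each old support onto the same sets as before. Indeed, making the changes in one support only gives a bijection which agrees with the previous one off this support.

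\smallskip
\emph{Step 2: the remaining bad boxes.} Call a bad $j$-box of $\xi_i$ \emph{loose} if it lies outside the $F_i$-images of the old supports, or if it belongs to a shallow group of an old patch $(i,D,\tau)$. Loose boxes lie in good $(j+1)$-cells. By (A2) and Lemma \ref{sparse}(ii), every bad $j$-cell which is not in a loose box is covered by a deep patch.

For each loose box $S$ of $\xi_i$ choose a point $z_S\in F_i^{-1}(S)$. By (\ref{F}) and Lemma \ref{sparse}(i), a set of diameter at most $L_j^7$ contains at most $2^{d+5}$ of these points, counted with multiplicity.

Put $\Lambda=\exp\sqrt{\ln L_j}$. We partition the loose boxes into \emph{clusters}, each with a ball $B(z,r)$ containing its points $z_S$, so that
\begin{equation}\label{balls}
r\ge L_j^5,\qquad\Lambda^4r\le L_j^6/3,\qquad\mbox{the balls }B(z,\Lambda^4r)\mbox{ are disjoint.}
\end{equation}
To do this, join two points $z_S$ if their distance is at most $L_j^6$. Each connected component has at most $2^{d+5}$ points. In each component start with one-point clusters and the balls $B(z_S,L_j^5)$. If two enlarged balls $B(z,\Lambda^4r)$ and $B(z',\Lambda^4r')$ meet, where $r\ge r'$, merge their clusters and use the ball $B(z,3\Lambda^4r)$. This happens fewer than $2^{d+5}$ times in a component. Since $\Lambda=L_j^{o(1)}$, the second inequality in (\ref{balls}) holds throughout. It also shows that enlarged balls from different components are disjoint.

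The points $z_S$ of a shallow group are within distance $CL_j^3$ of one another, so the group lies in one cluster. If the group is inner, the support of its patch lies in the corresponding ball $B(z,2r)$.

Call a cluster \emph{active} if $B(z,2r)$ contains a free point. We claim that a loose box $S$ which belongs to no inner group lies in an active cluster. If $S$ is outside the images of the old supports, then $z_S$ is free. Otherwise $S$ belongs to a shallow group of some $(i,D,\tau)$ which is not inner, so $S$ is within distance $CL_j^3$ of the complement of $D^+$. Points just outside an old support are free, because the old supports are $L_{j+1}$ apart. Hence there is a free point within distance $CL_j^3\le r$ of $z_S$, which proves the claim.

Keep all deep patches, and the shallow patches of inactive clusters. By (\ref{deep}) and (\ref{balls}), their supports miss the enlarged balls of all active clusters. It remains to cover the boxes of the active clusters.

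\smallskip
\emph{Step 3: partners for an active cluster.} Fix an active cluster and a free point $v\in B(z,2r)$. Put $x_i=F_i(v)$, and let $E_i$ be the union of the boxes of $\xi_i$ in the cluster. If $E_i$ is empty, omit below everything that concerns it. By (\ref{F}), $E_i^+\subset B(x_i,7r)$. A bad $j$-box of $\xi_i$ touching $E_i$ is loose by (\ref{deep}), and it belongs to the same cluster by (\ref{balls}). So $E_i$ is a $j$-defect, and it is light by Lemma \ref{sparse}(i).

The ball $B(v,L_j^7)$ meets at most one old support. Exchanging the colourings if necessary, we may assume that this support, if it exists, belongs to a patch $(1,D,\tau)$. Put $t=\Lambda^2r$. Choose $e\in\{-1,1\}^d$ so that $x_2+2te$ lies in the same $(j+1)$-cell as $x_2$, and put
\[
y_1=x_1-2te,\qquad y_2=x_2+2te .
\]
Each $y_i$ lies in a good $(j+1)$-cell of $\xi_i$. For $y_2$ this holds because $v$ is free. For $y_1$, note that $F_1^{-1}(y_1)\in B(v,L_j^7)$. Either this point is free, or $y_1\in D^+$. In the latter case $y_1\in D^+\setminus D$, because $x_1\notin D^+$ and $2t<L_{j+1}$.

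The cell containing $y_{i'}$ is therefore rich for $\xi_{i'}$. It contains a ball $B(y,9r)$ with $|y-y_{i'}|\le10r$. Choose $\sigma\in L_j\bbZ^d$ with $|h_\sigma x_i-y|\le L_j$. The $L_j^4$-neighbourhood of $h_\sigma E_i^+$ lies in $B(y,9r)$, so richness gives $\tau_i$ such that
\begin{equation}\label{partner}
\xi_{i'}\mbox{ accepts }(\xi_i,E_i)\mbox{ at }\tau_i\quad\mbox{and}\quad|h_{\tau_i}x_i-y_{i'}|\le11r .
\end{equation}

\smallskip
\emph{Step 4: gluing.} Put $b=\vf_1(v)+te$, $u_1=v+te$ and $u_2=v-te$. Then
\[
u_i=\tfrac12(x_i+y_{i'}),\qquad b=\tfrac12(-1)^i(x_i-y_{i'}),\qquad i=1,2 .
\]
Comparing this with (\ref{psi}) and (\ref{partner}), we find that
\begin{equation}\label{close}
|\psi_{i,\tau_i}(u_i)-b|\le11r\quad\mbox{and}\quad k_{\tau_i}E_i^+\subset B(u_i,13r).
\end{equation}

Apply Lemma \ref{glue} at $v$, with $s=2t$, to make the map equal to the constant $b$ on $B(v,2t)$. The balls $B(u_i,13\Lambda r)$, $i=1,2$, lie in $B(v,2t)$ and are at least $t$ apart. By (\ref{close}) we can apply the lemma again at each $u_i$, with $s=13r$, to make the map equal to $\psi_{i,\tau_i}$ on $B(u_i,13r)$. Now $(1,E_1,\tau_1)$ and $(2,E_2,\tau_2)$ are $j$-patches which cover the cluster.

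These changes take place in $B(v,2\Lambda^3r)\subset B(z,\Lambda^4r/2)$ and add at most $6/\ln\Lambda$ to the Lipschitz bound. By (\ref{balls}) we can make them for all active clusters at once. Let $\vf'$ be the result. The patches kept in Step 2 are not affected. Together with the new ones they cover all bad $j$-cells, and their supports are at least $L_j$ apart. So $\vf'$ is $j$-adapted, and its Lipschitz constant is at most $\lambda+20/L_j+6/\ln\Lambda\le\lambda+\kappa_j$.

Finally, Step 1 changes the map by at most $L_j^2$, and only within distance $L_j^3$ of the sets $k_\tau E$. Step 4 changes it only in balls of radius at most $L_j^6/3$ which contain a point $z_S$. Both $\vf_1$ and $\vf'$ are $1$-Lipschitz, so this second change is at most $L_j^6$. The remaining assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\cR$ be the set of colourings such that, for all sufficiently large $j$, every $j$-cell in $[-L_{j+1},L_{j+1})^d$ is good. By (\ref{up}), this fails for a given $j$ with probability at most $2^dL_j^{-3d}$. The Borel--Cantelli lemma gives (i).

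Let $\xi_1,\xi_2\in\cR$, and suppose that the defining property holds for both when $j\ge j_0$. For $J>j_0$ let $\xi_i^J$ be the periodic extension of the restriction of $\xi_i$ to $[-L_J,L_J)^d$. All $J$-cells of $\xi_1^J$ and $\xi_2^J$ are good, so the zero map is $J$-adapted for this pair, with no patches.

Apply Proposition \ref{descent} for $j=J-1,\dots,0$, starting with $\lambda=\rho$. We obtain a $0$-adapted $\rho^*$-Lipschitz map $\vf^J$. The steps with $j\ge j_0$ leave the value at the origin equal to $0$, since no bad $j$-cell is within distance $L_j^7$ of the origin. Hence
\begin{equation}\label{origin}
|\vf^J(0)|\le\sum_{j<j_0}L_j^7 .
\end{equation}

Let $F_1,F_2$ be associated with $\vf^J$, and let $u\in\bbR^d$. If $u$ lies in no support of the $0$-patches, then $F_1(u)$ and $F_2(u)$ lie in $0$-cells containing all colours. If $u$ lies in the support of $(i,D,\tau)$, then $F_i(u)$ lies in a $0$-box $S$ and $F_{i'}(u)\in h_\tau S$, where $\xi^J_i(S)=\xi^J_{i'}(h_\tau S)$.

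Put $f_J=F_2\circ F_1^{-1}$. In both cases we see that, for every $x\in\bbZ^d$, the colour $\xi_1^J(x)$ occurs in $\xi_2^J$ within distance $ML_0$ of $f_J(x)$. Likewise, the colour $\xi_2^J(x)$ occurs in $\xi_1^J$ within distance $ML_0$ of $f_J^{-1}(x)$.

By (\ref{F}), the maps $f_J$ satisfy (\ref{bilip}) with $K=2(M+1)$. By (\ref{origin}), the points $f_J(0)$ and $f_J^{-1}(0)$ stay bounded. So along a subsequence $f_J$ and $f_J^{-1}$ converge locally uniformly to a homeomorphism $f$ and its inverse. On any bounded set $\xi_i^J=\xi_i$ for large $J$. Hence the above statement about colours holds for $f,\xi_1,\xi_2$. This gives (\ref{haus}) with $\Delta=KML_0$. The bound (iii) follows from (\ref{par1}), since $(8m)^{1/d}$ is bounded in $d$. \qed

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}
For a set $A$ as in Corollary \ref{cor1}, give $x\in\bbZ^d$ the colour $1$ if $A$ meets $x+[0,1)^d$, and the colour $0$ otherwise. This i.i.d. colouring satisfies (\ref{FE}) for some $\delta>0$, and its set of ones is within Hausdorff distance $1$ of $A$. Do the same for $A'$. Theorem \ref{main} a.s. provides $f$ satisfying (\ref{bilip}) and $H(f(A),A')\le\Delta+K+1$. Let $Tx$ be a point of $A'$ nearest to $f(x)$. Then $T$ satisfies (\ref{rough}), and every point of $A'$ is within distance $2(\Delta+K+1)$ of $T(A)$. \qed

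\smallskip
For Corollary \ref{cor2}, let $K,\Delta$ be the constants corresponding to $\delta/2$, and put $N=\lceil2K\Delta+1\rceil^d$. Choose an integer $k$ with $k^d\ge N/\delta$, so large that a binomial variable with parameters $k^d-1$ and $\delta$ is at least $N$ with probability at least $1/2$.

Put $\eta'(z)=\eta(kz)$ if this colour occurs at least $N$ times in the block $kz+[0,k)^d$. Otherwise let $\eta'(z)$ be the most frequent colour in the block, with ties broken by a fixed order. In both cases $\eta'(z)$ occurs at least $N$ times in the block. By the choice of $k$, the colouring $\eta'$ satisfies (\ref{FE}) with $\delta/2$.

Apply Theorem \ref{main} to $\xi$ and $\eta'$. We obtain $T:\bbZ^d\to\bbZ^d$ with $\eta'\circ T=\xi$ and $|T-f|\le\Delta$. Each set $T^{-1}(z)$ has diameter at most $2K\Delta$, and so has at most $N$ points. Send these points to distinct sites of colour $\eta'(z)$ in the block of $z$. This defines a colour preserving injection $\iota$ within distance $k(\Delta+1)$ of $kf$. Such an injection of $\bbZ^d$ into itself is bi-Lipschitz, with a constant depending only on $k$, $K$ and $\Delta$. \qed

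\section{Appendix}\label{sec5}

\subsection{Applications}
Let $\Phi$ be an interaction on $\cA^{\bbZ^d}$ with $\sup_x\sum_{X\ni x}\|\Phi_X\|_\infty\le b$. Every Gibbs measure for $\Phi$ satisfies (\ref{FE}) with $\delta=e^{-2b}/q$. This includes the Ising and Potts models at any positive temperature, in particular at criticality and in states which are not translation invariant. Thus the set of plus spins in any such Ising state is a.s. roughly isometric to a Poisson process.

For $d=1$, a stationary finite Markov chain whose transition probabilities are all at least $\kappa>0$ satisfies (\ref{FE}) with $\delta=\kappa^2$.

Corollary \ref{cor1} also holds for Bernoulli subsets of an infinite, finitely generated, virtually abelian group with the induced word metric. Indeed, let $t_1,\dots,t_k$ represent the right cosets of a finite index subgroup $\bbZ^d$. The map $zt_i\mapsto z$ is a rough isometry of the group onto $\bbZ^d$, and it sends a Bernoulli subset with parameter $p$ onto one with parameter $1-(1-p)^k$.

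\subsection{Optimality of the distortion}\label{sharp}
We first recall the proof of (\ref{ER}). A union bound and the independence of disjoint cubes give
\[
P\{\ell_n\ge\ell\}\le(2n+1)^d(1-p)^{\ell^d},\qquad P\{\ell_n<\ell\}\le\exp\big(-\lfloor n/\ell\rfloor^d(1-p)^{\ell^d}\big),
\]
where the side is measured in lattice points. Take $\ell^d\sim(1\pm\ve)d\ln n/|\ln(1-p)|$, apply the Borel--Cantelli lemma along $n=2^k$, and use the monotonicity of $\ell_n$.

Now let $q=2$. Let $\xi$ and $\eta$ be i.i.d. colourings in which a colour $a$ has probabilities $\delta$ and $1-\delta$, respectively. Suppose that $f$ satisfies (\ref{bilip}) and (\ref{haus}) with some finite $K$ and $\Delta$. If $B(x,r)$ misses $\xi^{-1}(a)$, then $B(f(x),r/K)$ misses $f(\xi^{-1}(a))$. Hence $B(f(x),r/K-\Delta-1)$ misses $\eta^{-1}(a)$. Since $|f(x)|\le|f(0)|+K|x|$, the law (\ref{ER}) for both colourings gives, a.s.,
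\[
K\ge\Big(\frac{\ln\delta}{\ln(1-\delta)}\Big)^{1/d}\ge\frac12\big(\delta^{-1}\ln\delta^{-1}\big)^{1/d}.
\]
So the bound in Theorem \ref{main}(iii) is optimal up to an absolute factor, uniformly in $d$ and $\delta$.

\end{document}
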